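\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hdot}{\dot{H}^1}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\TTT}{\mathcal{T}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\EMPH}[1]{\medskip\noindent\textit{#1}.}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title[Radiation and bound states for energy-critical NLS]{Resolution into
radiation and bound states for bounded solutions of the energy-critical
Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

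\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

We study the asymptotic behaviour of large solutions of the focusing
energy-critical Schr\"odinger equation in space dimension $N\geq 5$:
\begin{equation}
\label{NLS}
\left\{
\begin{gathered}
i\partial_tu+\Delta u+|u|^{\frac{4}{N-2}}u=0,\\
u_{\restriction t=0}=u_0\in \hdot:=\hdot(\RR^N).
\end{gathered}\right.
\end{equation}
The local theory \cite{CW,TV} associates to $u_0$ a maximal solution
$u\in C^0([0,T_+),\hdot)$. Our only assumption will be
\begin{equation}
\label{bound}
B:=\sup_{0\leq t<T_+}\|\nabla u(t)\|_{L^2}<\infty .
\end{equation}
No restriction is put on $B$, and $T_+$ may be finite or infinite.

Besides scattering solutions, this class contains the stationary solutions
$Q\in\hdot$, such as
$W=\big(1+\frac{|x|^2}{N(N-2)}\big)^{1-\frac N2}$. When $Q\in L^2$, as $W$ is
for $N\geq5$, it contains the solitary waves
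\begin{equation}
\label{solitary}
e^{i(\xi\cdot x-|\xi|^2t)}Q(x-2t\xi),\qquad \xi\in\RR^N .
\end{equation}
For $N\geq7$ it is known to contain solutions made of two bubbles whose scales
separate \cite{Je}. According to the soliton resolution conjecture, every solution
satisfying \eqref{bound} is asymptotically the sum of a linear wave and of finitely
many rescaled solitary waves.

For the energy-critical wave equation, Duyckaerts, Kenig and Merle identified the
most concentrated profiles of a bounded solution in \cite{DKM15} and extracted
its radiation in \cite{DKM19}. With Jia, they obtained the complete decomposition
along a sequence of times \cite{DJKM}. For radial waves the decomposition holds
for all times \cite{DKM13,JL}. These results depend on finite speed of
propagation, together with monotonicity formulas or exterior energy estimates that
hold for data of any size. Such tools are not available for \eqref{NLS}.

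For large nonradial solutions of \eqref{NLS}, the only general result that we know
is \cite[Theorem 2]{DKM15}, stated for $N\in\{3,4,5\}$. It says that, along a
sequence of times, the most concentrated profiles have compact trajectories up to
symmetries. It leaves open the nature of the other profiles, their number, the
existence of a radiation term, and whether energy can be lost in the remainder of
the profile decomposition. We answer these questions when $N\geq5$, in terms of
the following notion, which is modelled on the $L^2$-compact solutions of Martel
and Merle \cite{MM}.

\begin{defi}
\label{D:bound}
A \emph{bound state} is a nonzero function
$U\in C^0(\RR,L^2)\cap L^\infty(\RR,H^1)$ which solves the equation in
\eqref{NLS} in the sense of distributions, and such that, for some function
$x(t)$, the set $\{U(t,\cdot+x(t)),\ t\in\RR\}$ has compact closure in $L^2$.
\end{defi}

The solitary waves \eqref{solitary} are bound states. No scaling parameter appears
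in the definition. We let $\ell(t)=\min(t,T_+-t)$.

\begin{theo}
\label{T:general}
Let $N\geq5$ and let $u$ be a solution of \eqref{NLS} satisfying \eqref{bound}.
Then $e^{-it\Delta}u(t)$ has a weak limit $v_0$ in $\hdot$ as $t\to T_+$. Let
$v(t)=e^{it\Delta}v_0$.

Let $\bar t_n\to T_+$. After extraction of a subsequence, there exist times $t_n$
with $|t_n-\bar t_n|\leq\frac1{10}\ell(\bar t_n)$, an integer
$0\leq J\leq C(N,B)$, bound states $U^1,\ldots,U^J$ and parameters
$\lambda_{j,n}>0$, $x_{j,n}\in\RR^N$ such that
\begin{equation}
\label{param}
\frac{\lambda_{j,n}^2}{\ell(t_n)}\to0,\qquad
j\neq k\Longrightarrow
\Big|\log\frac{\lambda_{j,n}}{\lambda_{k,n}}\Big|
+\frac{|x_{j,n}-x_{k,n}|}{\lambda_{j,n}}\to\infty,
\end{equation}
and
\begin{equation}
\label{decompo}
\lim_{n\to\infty}\bigg\|u(t_n)-v(t_n)-\sum_{j=1}^J
\frac{1}{\lambda_{j,n}^{\frac N2-1}}
U^j\Big(0,\frac{\cdot-x_{j,n}}{\lambda_{j,n}}\Big)\bigg\|_{\hdot}=0 .
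\end{equation}
\end{theo}

For radial solutions there is no need to select the times.

\begin{theo}
\label{T:radial}
Let $u$, $v$ be as in Theorem \ref{T:general}, and assume that $u$ is radial.
Then \emph{every} sequence $t_n\to T_+$ has a subsequence along which
\eqref{param} and \eqref{decompo} hold, with $J\leq C(N,B)$, $x_{j,n}=0$ and
radial bound states $U^j$.
\end{theo}

\begin{remark}
We do not prove that bound states are solitary waves, and so we do not prove the
soliton resolution conjecture. The theorems reduce it to this Liouville property.
If every bound state is of the form \eqref{solitary}, then Theorem \ref{T:general}
is the analog for \eqref{NLS} of the main result of \cite{DJKM}. If every radial
bound state is stationary, then Theorem \ref{T:radial} gives the resolution of
radial solutions for all times.

Definition \ref{D:bound} differs from the compactness property of \cite{DKM15}.
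A bound state has finite mass and a fixed scale, but its trajectory is only compact
in $L^2$. We do not exclude that it forms bubbles at much smaller scales.
\end{remark}

\begin{remark}
If $T_+=+\infty$ and $J=0$, then $u$ scatters, by the small data theory. If
$T_+<\infty$, the same theory gives $J\geq1$. In this case \eqref{decompo} shows
that, after extraction, $\nabla u(t_n)$ converges to $\nabla v(T_+)$ in
$L^2_{\loc}$ outside a set of at most $J$ points.
\end{remark}

\begin{remark}
The closest earlier result is Tao's construction of a compact attractor for
bounded solutions of mass-supercritical, energy-\emph{subcritical} equations in
dimension $N\geq5$ \cite{T07}. See also \cite{T04,LS} for global radial solutions.
In \cite{T07} the localized part of the solution stays at scale one, and
subcriticality gains a power of the frequency in the nonlinear estimates. For
\eqref{NLS} this gain is lost. The solution can concentrate, in finite or infinite
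time, at several unrelated scales, and one must show that no energy is spread over
the scales in between. For solutions of \eqref{NLS} below or near the ground state
we refer to \cite{KM,KV,Do,DM,NR} and to the recent preprint \cite{CH}.
\end{remark}

\begin{remark}
The assumption $N\geq5$ is essential to the proofs. It gives dispersive decay
faster than $|t|^{-2}$, and it is also the condition for $W$ to have finite mass.
\end{remark}

We now outline the argument. Its starting point is the double Duhamel formula
\cite{CKSTT,T07,KV}, which expresses $\|\nabla(u-v)(t)\|^2_{L^2}$ as an
interaction between the nonlinearity after time $t$ and the nonlinearity before
time $t$. At the critical exponent the integral diverges logarithmically. We
restore the summability by cutting the nonlinearity according to the \emph{size}
of $u$. Time separations of order $K^{-2}$ only see the region where
$|u|^{4/(N-2)}$ is of order $K^2$, and these regions are disjoint (Section
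\ref{S:expansion}). This is an adaptation of the endpoint argument of Keel and
Tao \cite{KT}. At a typical time, it reduces the kinetic energy of $u-v$ to the
contribution of finitely many scales.

In Section \ref{S:selection} we construct the times $t_n$ by descending through
these scales. At each of them we maximize the number of profiles, an idea taken
from \cite{DKM15}. Here it is applied from the largest scale to the smallest, and
it alternates with a choice of typical times that empties the intermediate scales.

Sections \ref{S:weak} and \ref{S:nonradiative} show that the limits obtained in
this way have finite mass. They follow the plan of Killip and Visan
\cite[Section 6]{KV} (additional decay, then negative regularity), but without
assuming any compactness.

Theorem \ref{T:radial} is proved in Section \ref{S:radial}. We use incoming and
outgoing projections, in the spirit of \cite{Pe,T04,LS}. Combined with a bound on
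the transfer of mass to high frequencies (Lemma \ref{L:growth}), they give a
superlinear inequality between the dyadic pieces of $u(t)$, valid at every time.

\subsection*{Notations}
We let
$$p=\frac{N+2}{N-2},\quad 2^*=p+1,\quad r=\frac{2N}{N+4},\quad
r'=\frac{2N}{N-4},\quad f(u)=|u|^{p-1}u,\quad V=|u|^{p-1}.$$
The norm of $L^q(\RR^N)$ is $\|\cdot\|_q$, the scalar product of $L^2$ is
$\langle\cdot,\cdot\rangle$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. The letters
$H,K,L,M$ denote elements of $2^{\mathbb Z}$, and $P_K$, $P_{\leq K}$, $P_{>K}$
are the usual smooth radial Littlewood--Paley multipliers. Unless otherwise
stated, constants depend only on $N$ and $B$. The rescaled solution is
$$u^{t,K}(s,x)=K^{1-\frac N2}u\big(t+K^{-2}s,K^{-1}x\big).$$
We use freely the dispersive estimate
$\|e^{it\Delta}g\|_{q'}\leq C|t|^{-N(\frac1q-\frac12)}\|g\|_q$, $1\leq q\leq2$.
By Bernstein's inequality, $|t|^{-1}$ can be replaced there by
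$\min(K^2,|t|^{-1})$ if $g$ has frequencies $O(K)$.

\section{Weak solutions}
\label{S:weak}

\subsection{Definition and first properties}
Limits of rescaled solutions are not known to be continuous in $\hdot$. We call
\emph{weak solution} on an interval $I$ a solution in the sense of distributions
such that $\|u\|_{L^\infty(I,\hdot)}\leq B$. Since
$|\nabla f(u)|\leq CV|\nabla u|$, the Sobolev and H\"older inequalities give
\begin{equation}
\label{basic}
\|V\|_{N/2}+\|f(u)\|_{(2^*)'}+\|\nabla f(u)\|_r\leq C .
\end{equation}
Hence $\partial_tu\in L^\infty(I,\dot H^{-1})$. It follows that $u$ is weakly
continuous in $\hdot$, satisfies Duhamel's formula, and
\begin{equation}
\label{holder}
\|u(t)-u(s)\|_2\leq C|t-s|^{1/2}.
\end{equation}
If $u(t)\in L^2$ for one $t$, then
$u\in L^\infty_{\loc}H^1\cap W^{1,\infty}_{\loc}H^{-1}$, so that $\|u(t)\|_2$ is
constant.

Let $u_n$ be weak solutions on intervals exhausting $\RR$. We write $u_n\to U$
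for the convergence in $C^0_{\loc}(\RR,L^2_{\loc})$. Then $U$ is a weak solution
on $\RR$, and $u_n(s_n)\rightharpoonup U(s)$ in $\hdot$ whenever $s_n\to s$. By
\eqref{holder} and the theorems of Rellich and Ascoli, any such sequence $u_n$ has
a convergent subsequence.

Let $\delta=\frac1{100}$ and $m(\xi)=\min(|\xi|^{1+\delta},1)$. For any real
number $K>0$ we set $\mu(t,K)=K^2\|m(D/K)u(t)\|_2^2$. With
$c(t,L)=L\|P_Lu(t)\|_2$, we have
\begin{equation}
\label{mu}
\begin{gathered}
\mu(t,K)\approx\sum_L\min\Big(\big(\tfrac LK\big)^{2\delta},
\big(\tfrac KL\big)^2\Big)c(t,L)^2,\\
\sum_{K\in2^{\mathbb Z}}\mu(t,K)\approx\|\nabla u(t)\|_2^2 .
\end{gathered}
\end{equation}

\begin{lemma}
\label{L:growth}
Let $u$ be a weak solution on $I$, and $s,t\in I$. Then
$$\mu(s,K)\leq C\big(1+K^2|s-t|\big)^{1+\delta}\mu(t,K).$$
\end{lemma}

\begin{proof}
Write $u=u_1+u_2$, with $u_2=m(D)^2u$, and $\mu=\mu(t,1)$. Then
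$\|u_2\|_2\leq\mu^{1/2}$. Since $\hat u_1$ is supported in $\{|\xi|\leq1\}$, we
also have $\|u_1\|_{r'}\leq C\|\Delta u_1\|_2\leq C\mu^{1/2}$. The function
$m(D)u$ belongs to $L^\infty H^1\cap W^{1,\infty}H^{-1}$ and $V$ is real, so that
$$|\partial_t\mu|=2\Big|\im\int Vu\,\overline{u_2}\Big|
=2\Big|\im\int Vu_1\overline{u_2}\Big|
\leq2\|V\|_{N/2}\|u_1\|_{r'}\|u_2\|_2\leq C\mu .$$
By scaling, $\mu(s,k)\leq C\mu(t,k)$ whenever $k^2|s-t|\leq1$. Let
$\tau=1+K^2|s-t|$ and $k=K\tau^{-1/2}$. Since
$m(\xi/K)\leq m(\xi/k)\leq\tau^{\frac{1+\delta}2}m(\xi/K)$, we get
$$\mu(s,K)\leq\tau\mu(s,k)\leq C\tau\mu(t,k)\leq C\tau^{1+\delta}\mu(t,K).
\qedhere$$
\end{proof}

\subsection{The radiation term}
\label{SS:radiation}
Assume that $s\neq t$ lies between $t$ and $s'$. By Duhamel's formula,
\eqref{basic} and the dispersive estimate for $q=r$, whose rate is $|t|^{-2}$,
\begin{equation}
\label{far}
\big\|\nabla\big(e^{i(t-s)\Delta}u(s)-e^{i(t-s')\Delta}u(s')\big)\big\|_{r'}
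\leq\frac{C}{|t-s|}.
\end{equation}
Let $u$ be as in Theorem \ref{T:general}. If $T_+=+\infty$, then
$\nabla e^{-is\Delta}u(s)$ is bounded in $L^2$ and, by \eqref{far}, converges in
$L^{r'}$ as $s\to\infty$. If $T_+<\infty$, then by \eqref{holder} $u$ extends to a
weak solution on $[0,T_+]$. In both cases the weak limit $v_0$ exists. In the
second case $u(T_+)=v(T_+)$ and
\begin{equation}
\label{L2limit}
\|u(t)-v(t)\|_2\leq C(T_+-t)^{1/2}.
\end{equation}
We also let $v_-(t)=e^{it\Delta}u_0$. If $w$ is $v$ or $v_-$, then
\begin{equation}
\label{free}
\begin{cases}
\|w(t)\|_{2^*}\to0\text{ as }t\to\infty,&\text{if }T_+=+\infty,\\
\{w(t),\ 0\leq t\leq T_+\}\text{ is compact in }\hdot,&\text{if }T_+<\infty.
\end{cases}
\end{equation}

\begin{defi}
A weak solution $U$ on $\RR$ is \emph{nonradiative} if
$e^{-it\Delta}U(t)\rightharpoonup0$ in $\hdot$ as $t\to+\infty$ and as
$t\to-\infty$.
\end{defi}

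By \eqref{far}, this is equivalent to
\begin{equation}
\label{NR}
\forall s\neq t,\qquad\|\nabla e^{i(t-s)\Delta}U(s)\|_{r'}\leq C|t-s|^{-1}.
\end{equation}
In particular, limits of nonradiative solutions are nonradiative.

We say that a sequence $(t_n,K_n)$ is \emph{admissible} if $t_n\to T_+$ and
$K_n^2\ell(t_n)\to\infty$. In this case, by \eqref{free}, all spatial translates
of $v^{t_n,K_n}(t)$ and $v_-^{t_n,K_n}(t)$ tend weakly to $0$. Taking $s'=0$ or
$s'\to T_+$ in \eqref{far} and rescaling, we conclude that \emph{every limit of
spatial translates of $u^{t_n,K_n}$ is nonradiative}.

\subsection{Regions without concentration}
We measure the concentration of a weak solution at scale $1/K$ by two
scale-invariant quantities:
$$\omega(t,K)=\|P_Ku(t)\|_{2^*},\qquad b(t,K)=K^N|E_K(t)|,$$
where $E_K(t)=\{x:\ K^2<V(t,x)\leq4K^2\}$. On this set $|u|>K^{\frac N2-1}$. By
Bernstein's inequality, there is a dyadic constant $c_1\leq1$ such that
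$|P_{\leq c_1K}u|\leq\frac12K^{\frac N2-1}$. Chebyshev's inequality then gives
$b\leq CK^2\|P_{>c_1K}u\|_2^2$, and thus
\begin{equation}
\label{b_mu}
\omega(t,K)^2+b(t,K)\leq C\mu(t,K)\leq C.
\end{equation}
If we use the $L^2$ norm only for $P_{>MK}u$, where $M\geq1$, and the $L^{2^*}$
norm for the intermediate frequencies, we obtain
\begin{equation}
\label{b_omega}
b(t,K)\leq C\Big(\sum_{c_1K<L\leq MK}\omega(t,L)\Big)^{p+1}+CM^{-2}.
\end{equation}
For $R\geq1$, let
$$\NNN_R(t,K)=\big\{(s,L):\ |s-t|\leq R^2K^{-2},\ K/R\leq L\leq RK\big\}.$$
Observe that
\begin{equation}
\label{compose}
(s,L)\in\NNN_R(t,K)\Longrightarrow\NNN_{R'}(s,L)\subset\NNN_{2RR'}(t,K).
\end{equation}

\begin{lemma}
\label{L:decay}
There exist $\eta,\kappa\in(0,1)$ with the following property. Let $u$ be a weak
solution on $I$, $t_0\in I$ and $R\geq1$. Assume that every
$(s,L)\in\NNN_R(t,K)$ satisfies $s\in I$, $s\geq t_0$ and
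$$\omega(s,L)\leq\eta,\qquad
\omega_0(s,L):=\big\|P_Le^{i(s-t_0)\Delta}u(t_0)\big\|_{2^*}\leq\frac1R .$$
Then $\omega+b\leq CR^{-\kappa}$ on $\NNN_{R^{1/4}}(t,K)$.
\end{lemma}

\begin{proof}
\EMPH{Step 1} Let $M\geq2/c_1$, and assume that the times occurring in
$\NNN_{M^3}(t,K)$ lie in $I\cap[t_0,\infty)$. Let $\Omega$ be the supremum of
$\omega$ on this set. We prove
\begin{equation}
\label{recurrence}
\omega(t,K)\leq\omega_0(t,K)+CM^{-1/2}+C(\log M)^5\,\Omega^p .
\end{equation}
We may assume $K=1$. The function
$\int_{t_0}^{t-M^2}e^{i(t-s)\Delta}P_1f(u(s))\,ds$ is $O(1)$ in $L^2$ by
Duhamel's formula, and $O(M^{-2})$ in $L^{r'}$ by \eqref{far}. Since
$\frac1{2^*}=\frac12(\frac12+\frac1{r'})$, it is $O(M^{-1})$ in $L^{2^*}$. On
$[t-M^2,t]$ we use the dispersive estimate for $q=(2^*)'$, whose rate is
$|t|^{-1}$. This gives
$$\omega(t,1)\leq\omega_0(t,1)+CM^{-1}
+C\log M\sup_{t-M^2\leq s\leq t}\|P_1f(u(s))\|_{(2^*)'} .$$
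Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on
$[4,\infty)$. Write $f(u)=f_1+f_2+f_3$, where $f_1=\chi(M^2V)f(u)$ and
$f_3=\ind_{\{V>M^2\}}f(u)$. By \eqref{basic},
\begin{align*}
\|P_1f_1\|_{(2^*)'}&\leq C\|\nabla f_1\|_{(2^*)'}
\leq C\big\|V\ind_{\{V\leq4M^{-2}\}}\big\|_N\leq CM^{-1},\\
\|P_1f_3\|_{(2^*)'}&\leq C\|f_3\|_r
\leq CM^{-1}\big\|V^{\frac{N+4}4}\big\|_r\leq CM^{-1}.
\end{align*}
The function $f_2$ vanishes outside the sets $E_L$, $1/M\leq L\leq M$. By
\eqref{b_omega}, with $M^2$ instead of $M$,
$$\|f_2\|_{(2^*)'}\leq C\Big(\sum_{1/M\leq L\leq M}b(s,L)\Big)^{\frac p{p+1}}
\leq C(\log M)^{p+1}\Omega^p+CM^{-1}.$$
Since $p\leq7/3$, we obtain \eqref{recurrence}.

\EMPH{Step 2} Let $q=\frac{1+p}2$, $\eta_k=\eta^{q^k}$, $R_0=1$ and
$R_{k+1}=2\eta_k^{-15}R_k$. We claim that if $\omega\leq\eta$ and
$\omega_0\leq\eta_k/2$ on $\NNN_{R_k}(t,K)$, then $\omega(t,K)\leq\eta_k$.

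This is clear for $k=0$. Assume the claim for $k$, and its hypothesis for $k+1$.
By \eqref{compose}, $\omega\leq\eta_k$ on $\NNN_{\eta_k^{-15}}(t,K)$. Taking
$\frac12\eta_k^{-5}<M\leq\eta_k^{-5}$ in \eqref{recurrence}, we find
$$\omega(t,K)\leq\tfrac12\eta_{k+1}+C\eta_k^{5/2}+C|\log\eta_k|^5\eta_k^p
\leq\eta_{k+1}$$
if $\eta$ is small, because $q<p<5/2$. The claim follows.

\EMPH{Step 3} We may assume that $R$ is large. With $a=\frac{16}{q-1}$, we have
$R_k\leq\eta_k^{-a}$. Let $k$ be the largest integer such that
$\eta_k^{-a}\leq\frac12R^{1/2}$. Then $2/R\leq\eta_k\leq CR^{-1/(2aq)}$. By Step 2
and \eqref{compose}, $\omega\leq\eta_k$ on $\NNN_{R^{1/2}}(t,K)$. The bound on $b$
follows from \eqref{b_omega} with $\frac12R^{1/4}<M\leq R^{1/4}$.
\end{proof}

The number $\eta$ is fixed from now on.

\section{Properties of nonradiative solutions}
\label{S:nonradiative}

Let $\RRR$ be the set of nonzero nonradiative solutions for which there exists
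$K_0$ such that
\begin{equation}
\label{no_large}
\forall t\in\RR,\ \forall K<K_0,\qquad\omega(t,K)\leq\eta .
\end{equation}

\begin{prop}
\label{P:mass}
There exist $\nu,c_0>0$ such that any $U\in\RRR$ has the following properties,
where $C_U$ may depend on $U$.
\begin{enumerate}
\item $U(t)\in L^2$, and $\|P_KU(t)\|_2\leq C_UK^\nu$ for all $t$ and $K$.
\item $\|\nabla U(t)\|_2\geq c_0$ for all $t$.
\item If $\Pi$ is $P_H$ or $P_{\leq H}$, and $g=\nabla f(U)$, then
\begin{equation}
\label{double}
\|\Pi\nabla U(t)\|_2^2=-\int_t^{+\infty}\!\!\int_{-\infty}^t
\big\langle e^{-is\Delta}\Pi g(s),e^{-is'\Delta}\Pi g(s')\big\rangle\,ds'\,ds,
\end{equation}
and the integrand is bounded by $C_U\min(H^2,|s-s'|^{-1})^{2+2\nu}$.
\end{enumerate}
\end{prop}

\begin{proof}
\EMPH{Step 1: additional decay} By \eqref{NR} and interpolation,
$$\|P_Le^{i(s-t_0)\Delta}U(t_0)\|_{2^*}\leq CL^{-1}|s-t_0|^{-1/2}.$$
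The assumption on $\omega_0$ in Lemma \ref{L:decay} therefore holds if $-t_0$ is
large. If we had $\omega\leq\eta$ everywhere, that lemma would give $U=0$. So
there is a smallest dyadic $K$ such that $\sup_t\omega(t,K)>\eta$. After
rescaling we may assume that it is $1$. With this normalization, the constants
below depend only on $N$ and $B$.

Lemma \ref{L:decay} with $R=1/(2K)$ gives $b(t,K)\leq CK^\kappa$ for $K<1$. Let
$\rho=\frac N2-\frac\kappa4>2$. Then
$$\int|U(t)|^{(p-1)\rho}\leq C\sum_KK^{-\kappa/2}b(t,K)\leq C .$$
Define $q\in(1,2)$ and $\nu\in(0,\frac12)$ by $\frac1q=\frac1\rho+\frac12$ and
$\frac N\rho=2+2\nu$. Then $\|g(s)\|_q\leq C$, and the dispersive estimate gives
the bound on the integrand of \eqref{double}. Since $U$ is nonradiative,
$e^{-it\Delta}\Pi\nabla U(t)$ is the weak limit in $L^2$ of
$-i\int_t^Te^{-is\Delta}\Pi g\,ds$ as $T\to\infty$, and of
$i\int_{-T'}^te^{-is'\Delta}\Pi g\,ds'$ as $T'\to\infty$. Taking the scalar
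product and passing to the two limits one after the other, we get \eqref{double}.

\EMPH{Step 2: finite mass} Let $y_K=\sup_t\|P_KU(t)\|_2\leq C/K$. By
\eqref{double} with $\Pi=P_K$,
\begin{equation}
\label{yK}
y_K\leq CK^{2\nu}\sup_s\|P_Kf(U(s))\|_q .
\end{equation}
In particular $y_K\leq CK^{2\nu-1}$. By Step 1 and H\"older's inequality,
$$\|f(U(\cdot-h))-f(U)\|_q\leq C\|U(\cdot-h)-U\|_2
\leq C\sum_L\min(1,L|h|)\,y_L .$$
The kernel of $P_K$ has mean zero, so that \eqref{yK} implies
$$y_K\leq CK^{2\nu}\sum_L\min(1,L/K)\,y_L.$$
Consequently, if $y_K\leq CK^{-\gamma}$ for $K\leq1$, with $0<\gamma<1$, then
$y_K\leq CK^{2\nu-\gamma}$ for $K\leq1$. After finitely many iterations we can
take $\gamma=\nu$, which proves (1).

\EMPH{Step 3: lower bound} There is a time at which
$\eta<\|P_1U\|_{2^*}\leq C\|U\|_2$. The mass is conserved, and thus
$\|U(t)\|_2\geq\eta/C$ for all $t$. Since $\|P_{\leq K}U(t)\|_2\leq CK^\nu$, we
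have $\|P_{>K}U(t)\|_2\geq\eta/(2C)$ for a fixed small $K$. This gives (2), which
is invariant by scaling.
\end{proof}

\section{Expansion of the kinetic energy}
\label{S:expansion}

\subsection{The contribution of one scale}
Let $D=([0,4]\times[-4,0])\setminus([0,1]\times[-1,0])$ and
$$\TTT(g,h)=-\iint_D\big\langle e^{-is\Delta}g(s),e^{-is'\Delta}h(s')\big\rangle
\,ds\,ds' .$$

\begin{lemma}
\label{L:bilinear}
There exists $\sigma\in(0,1)$ such that the exponents defined by
$\frac1{r_\pm}=\frac12+\frac{2\pm\sigma}N$ belong to $(1,2)$, and $\TTT$ is
bounded on $Y\times Y$, where
$$Y=L^2\big((-4,4),L^{r_+}\big)+L^2\big((-4,4),L^{r_-}\big).$$
\end{lemma}

\begin{proof}
We argue as in \cite[Lemma 4.1]{KT}. The set $D$ is the union of two rectangles on
which $s-s'\geq1$. By the dispersive estimate, $\TTT$ is bounded on
$L^2_tL^{q_1}_x\times L^2_tL^{q_2}_x$ when $(\frac1{q_1},\frac1{q_2})=(1,1)$. By
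the endpoint Strichartz estimate
$\|\int e^{-is\Delta}g\,ds\|_2\leq C\|g\|_{L^2_tL^{(2^*)'}_x}$ of \cite{KT}, it is
also bounded at the points $(\frac12,\frac12+\frac1N)$ and
$(\frac12+\frac1N,\frac12)$. By interpolation, it is bounded on the triangle with
these three vertices. The point $(\frac12+\frac2N,\frac12+\frac2N)$ is interior to
this triangle, because $N\geq5$.
\end{proof}

Let $u$ be a weak solution on $I$. We extend $f(u)$ by $0$ outside $I$. With
$g=\nabla f(u^{t,K})$, we set
$$T(t,K)=\TTT(g,g),\qquad\Gamma(t,K)=\|g\|_Y^2,$$
so that $|T|\leq C\Gamma$. We write $T[u]$, $\Gamma[u]$ when the solution has to
be specified. By inclusion of the time intervals,
\begin{equation}
\label{shift}
|t'-t|\leq4K^{-2}\Longrightarrow\Gamma(t',K)\leq C\,\Gamma(t,K/2).
\end{equation}
If $\Pi$ is $P_H$ or $P_{\leq H}$, we define $T^\Pi$ in the same way as $T$, with
$\Pi f(u)$ in place of $f(u)$. We still have $|T^\Pi|\leq C\Gamma$, uniformly in
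$H$. For $U\in\RRR$, formula \eqref{double} reads
\begin{equation}
\label{double2}
\|\Pi\nabla U(t)\|_2^2=\sum_KT^\Pi[U](t,K),
\end{equation}
and this series converges uniformly in $t$.

\begin{lemma}
\label{L:energy}
Let $u$ be as in Theorem \ref{T:general}. As $t\to T_+$,
$$\|\nabla(u-v)(t)\|_2^2=\sum_KT(t,K)+o(1).$$
\end{lemma}

\begin{proof}
Let $z(s)=\nabla e^{-is\Delta}u(s)$, extended by $\nabla u_0$ for $s<0$ and by
$\nabla v_0$ for $s\geq T_+$. Let
$$S_K=\big\langle z(t)-z(t+K^{-2}),\,z(t)-z(t-K^{-2})\big\rangle .$$
By Duhamel's formula and scaling, $S_{K/2}-S_K=T(t,K)$. (To justify this, apply
$P_{\leq H}$ and let $H\to\infty$.) As $K\to\infty$, $S_K\to0$, because $u$ is
continuous in $\hdot$. As $K\to0$, the second factor is eventually constant, and
$S_K$ converges to
$$\langle z(t)-\nabla v_0,z(t)-\nabla u_0\rangle
=\|\nabla(u-v)(t)\|_2^2+\langle z(t)-\nabla v_0,\nabla v_0-\nabla u_0\rangle .$$
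The last term tends to $0$ as $t\to T_+$, by the definition of $v_0$.
\end{proof}

\subsection{Summation over the scales}
Let $a(t,L)=\|\nabla u(t)\|_{L^2(E_L(t))}$. The sets $E_L(t)$ are disjoint, and
thus $\sum_La(t,L)^2\leq B^2$. With $d(K,L)=\min(K/L,L/K)$, define
$$\alpha(t,K)=\sum_Ld(K,L)^\sigma a(t,L)^2,\qquad
\beta(t,K)=\sum_Ld(K,L)^\sigma b(t,L)^{2/N}$$
for $t\in I$, and $\alpha=\beta=0$ for $t\notin I$. Then
\begin{equation}
\label{sum_alpha}
\sum_K\alpha(t,K)\leq C,\qquad\beta(t,K)\leq C .
\end{equation}
Finally, let
$$\bar\alpha(t,K)=K^2\int_{|s-t|\leq4K^{-2}}\alpha(s,K)\,ds,\qquad
\bar\beta(t,K)=\sup_{|s-t|\leq4K^{-2}}\beta(s,K).$$

\begin{lemma}
\label{L:sum}
We have $\Gamma\leq C\bar\alpha\bar\beta\leq C$. For each choice of the sign,
\begin{equation}
\label{one_side}
|T(t,K)|^2\leq CK^2\int_{0\leq\pm(s-t)\leq4K^{-2}}\beta(s,K)\,ds .
\end{equation}
There is $\kappa_1>0$ such that, under the assumptions of Lemma \ref{L:decay},
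\begin{equation}
\label{beta_small}
\bar\beta(t,K)\leq CR^{-\kappa_1}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $K=1$. By H\"older's inequality and \eqref{b_mu},
\begin{equation}
\label{level}
\big\|\ind_{E_L}\nabla f(u(s))\big\|_{r_\pm}
\leq CL^2|E_L|^{\frac{2\pm\sigma}N}a(s,L)
\leq CL^{\mp\sigma}b(s,L)^{1/N}a(s,L).
\end{equation}
We use $r_+$ when $L\geq1$ and $r_-$ when $L<1$. Summing in $L$ with the
Cauchy--Schwarz inequality, we obtain
$$\big\|\ind_{\{V>1\}}\nabla f(u(s))\big\|_{r_+}^2
+\big\|\ind_{\{V\leq1\}}\nabla f(u(s))\big\|_{r_-}^2
\leq C\alpha(s,1)\beta(s,1).$$
This gives the bound on $\Gamma$. It also gives \eqref{one_side}, since
$\TTT(g,g)=\TTT(\ind_{s>0}\,g,\ind_{s<0}\,g)$. For \eqref{beta_small}, we may
assume $R\geq16$. Lemma \ref{L:decay} then yields
$\beta(s,1)\leq CR^{-2\kappa/N}+CR^{-\sigma/4}$ for $|s-t|\leq4$.
\end{proof}

\subsection{Profiles at a fixed scale}
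\begin{defi}
Let $u_n$ be weak solutions on intervals exhausting $\RR$. A \emph{family of
profiles} of $u_n$ is a finite, possibly empty, family $(U^j,x_n^j)_{1\leq j\leq J}$
such that $u_n(\cdot,\cdot+x_n^j)\to U^j\neq0$, and $|x_n^j-x_n^k|\to\infty$ for
$j\neq k$. It is \emph{complete} if it cannot be enlarged, even after extraction
of a subsequence.
\end{defi}

By orthogonality, $\sum_j\|\nabla U^j(0)\|_2^2\leq B^2$. Assume that all nonzero
limits of translates of $u_n$, along subsequences, belong to $\RRR$. Then
$J\leq B^2/c_0^2$ by Proposition \ref{P:mass}, and some subsequence has a complete
family of profiles.

\begin{lemma}
\label{L:decoupling}
Let $(U^j,x_n^j)_j$ be a complete family of profiles of $u_n$. Then, for all $K$,
$$\lim_{n\to\infty}T[u_n](0,K)=\sum_jT[U^j](0,K).$$
The same holds with $T^\Pi$ in place of $T$.
\end{lemma}

\begin{proof}
We may assume $K=1$. All functions are restricted to $|s|\leq4$. Let
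$\Omega_{n,R}$ be the union of the balls of centers $x_n^j$ and radius $R$.

\EMPH{Step 1} We prove that for all $\eps>0$,
\begin{equation}
\label{tight}
\lim_{R\to\infty}\limsup_{n\to\infty}\sup_{|s|\leq4}
\big|\{|u_n(s)|>\eps\}\setminus\Omega_{n,R}\big|=0 .
\end{equation}
The set where $|P_{>L}u_n(s)|>\eps/2$ has measure at most $C(L\eps)^{-2}$. It is
thus sufficient to show that, for fixed $L$, there exists $R$ such that
$|P_{\leq L}u_n(s)|\leq\eps/2$ outside $\Omega_{n,R}$ for large $n$. Otherwise we
find, along a subsequence, points $(s_n,y_n)$ such that
$|P_{\leq L}u_n(s_n,y_n)|>\eps/2$ and $|y_n-x_n^j|\to\infty$ for all $j$. Any
limit of $u_n(\cdot,\cdot+y_n)$ is then nonzero, which contradicts completeness.

\EMPH{Step 2} Let $V_n=|u_n|^{p-1}$ and $g_n=\nabla f(u_n)$. Fix $H\geq1$, and let
$h_n=\ind_{\{H^{-2}<V_n\leq H^2\}}g_n$. By \eqref{level},
$\|g_n-h_n\|_Y\leq CH^{-\sigma}$. The sequence $h_n$ is bounded in
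$L^\infty_tL^2_x$. By \eqref{tight} and H\"older's inequality,
\begin{equation}
\label{outside}
\lim_{R\to\infty}\limsup_{n\to\infty}
\big\|h_n-\ind_{\Omega_{n,R}}h_n\big\|_Y=0 .
\end{equation}
After extraction, $h_n(\cdot,\cdot+x_n^j)$ has a weak limit $h^j$ in $L^2_{t,x}$.
Since $g_n(\cdot,\cdot+x_n^j)$ tends to $\nabla f(U^j)$ in the sense of
distributions, $\|\nabla f(U^j)-h^j\|_Y\leq CH^{-\sigma}$.

By local smoothing \cite{CS,Sj,Ve}, $\varphi\mapsto e^{is\Delta}\varphi$ is
continuous from $L^2$ to $L^2_{\loc}(\RR,H^{1/2}_{\loc})$. It is therefore compact
from $L^2$ to $L^2(I\times\{|x|\leq R\})$, for any bounded interval $I$, and its
adjoint $h\mapsto\int_Ie^{-is\Delta}h\,ds$ is compact as well. Consequently
$$\int_Ie^{-is\Delta}\big(\ind_{\Omega_{n,R}}h_n\big)ds
-\sum_j\Big(\int_Ie^{-is\Delta}\big(\ind_{|x|\leq R}h^j\big)ds\Big)(\cdot-x_n^j)$$
tends to $0$ in $L^2$. The terms of the sum are asymptotically orthogonal. As $D$
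is the union of two rectangles, we deduce
$$\TTT\big(\ind_{\Omega_{n,R}}h_n,\ind_{\Omega_{n,R}}h_n\big)\longrightarrow
\sum_j\TTT\big(\ind_{|x|\leq R}h^j,\ind_{|x|\leq R}h^j\big).$$
We conclude by letting $R\to\infty$ and then $H\to\infty$, using \eqref{outside}
and Lemma \ref{L:bilinear}. The argument also applies to $T^\Pi$, since $\Pi$ is
bounded on $L^2$ and on $Y$, and commutes with translations.
\end{proof}

\begin{lemma}
\label{L:splitting}
Let $U\in\RRR$ and let $s_k$ be any real sequence. After extraction,
$U(s_k+\cdot)$ has a complete family of profiles, and this family is not empty. If
it consists of a single profile $(U^1,y_k)$, then $U(s_k,\cdot+y_k)\to U^1(0)$ in
$L^2$.
\end{lemma}

\begin{proof}
Conditions \eqref{NR} and \eqref{no_large} pass to the limit. All nonzero limits
of translates of $U$ are thus in $\RRR$, and a complete family $(U^j,y_k^j)_j$
exists after extraction. By \eqref{double2} and Lemma \ref{L:decoupling}, for
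every $H$,
$$\|P_H\nabla U(s_k)\|_2^2\longrightarrow\sum_j\|P_H\nabla U^j(0)\|_2^2 .$$
Moreover $\|P_HU(s_k)\|_2\leq C_U\min(H^\nu,H^{-1})$. If the family were empty, we
would get $\|U(s_k)\|_2\to0$, contradicting the conservation of mass. If it has
one element, then $P_HU(s_k,\cdot+y_k)$ converges strongly for each $H$, and we
can sum in $H$.
\end{proof}

\section{Strong convergence to bound states}
\label{S:selection}

This section is devoted to the proof of Theorem \ref{T:general}. We fix dyadic
numbers $K_n^0$ such that
$$100\leq(K_n^0)^2\,\ell(\bar t_n)<400 .$$
They tend to $0$ if $T_+=+\infty$, and to $+\infty$ if $T_+<\infty$. Subsequences
are extracted without changing the notation.

\subsection{Chains of scales}
\begin{defi}
A \emph{chain of length $m\geq0$} consists of times $t_n$ and of dyadic numbers
$K_n^1,\ldots,K_n^m$ such that, for $1\leq k\leq m$:
\begin{enumerate}
\item[(a)] $K_n^k/K_n^{k-1}\to\infty$;
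\item[(b)] $u^{t_n,K_n^k}$ has a complete, nonempty family of profiles, which are
all bound states and belong to $\RRR$;
\item[(c)] $\displaystyle\lim_{M\to\infty}\limsup_{n\to\infty}
\sum_{MK_n^{k-1}\leq K\leq K_n^k/M}\Gamma(t_n,K)=0$.
\end{enumerate}
\end{defi}

We begin with the chain of length $0$ given by $t_n=\bar t_n$, and apply the
following lemma repeatedly. Because of (a), the times will move by at most
$3(K_n^0)^{-2}\leq\frac1{10}\ell(\bar t_n)$ in total. In particular the sequences
$(t_n,K_n^k)$, $k\geq1$, are admissible.

\begin{lemma}
\label{L:step}
Consider a chain of length $m$ obtained in this way. After extraction, one can move
$t_n$ by at most $2(K_n^m)^{-2}$ so that it remains a chain, and so that either it
extends to a chain of length $m+1$, or
\begin{equation}
\label{last}
\lim_{M\to\infty}\limsup_{n\to\infty}\sum_{K\geq MK_n^m}\Gamma(t_n,K)=0 .
\end{equation}
\end{lemma}

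\begin{proof}
Write $K_n=K_n^m$. Any displacement of $t_n$ by at most $2K_n^{-2}$ preserves the
chain, after extraction. Indeed the profiles in (b) are translated in time, and
(c) is preserved by \eqref{shift}.

\EMPH{Step 1: a typical time} By Fubini's theorem and \eqref{sum_alpha},
$$K_n^2\int_{|t-t_n|\leq K_n^{-2}}\sum_{K\geq K_n}\bar\alpha(t,K)\,dt\leq C .$$
Moving $t_n$ by at most $K_n^{-2}$, we can thus assume
\begin{equation}
\label{typical}
\sum_{K\geq K_n}\bar\alpha(t_n,K)\leq C .
\end{equation}
After extraction, the limits $\mu_M=\lim_n\mu(t_n,MK_n)$ and
$\beta_M=\lim_n\bar\beta(t_n,MK_n)$ exist for all $M$. By \eqref{mu} and Fatou's
lemma, $\sum_M\mu_M<\infty$. Lemma \ref{L:growth} and \eqref{b_mu} then give, for
every $R\geq1$,
\begin{equation}
\label{cone}
\lim_{M\to\infty}\limsup_{n\to\infty}\sup_{|s-t_n|\leq R^2(MK_n)^{-2}}
(\omega+b)(s,MK_n)=0 .
\end{equation}
By dominated convergence in the sum defining $\beta$, it follows that
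$\beta_M\to0$ as $M\to\infty$.

\EMPH{Step 2: the next scale} For each large dyadic $R$, we use \eqref{cone} to
choose a dyadic $M(R)\geq R$ such that the $\limsup$ in \eqref{cone} is smaller
than $\eta$ for all $M\geq M(R)$. Let $L_n(R)$ be the smallest dyadic number
$L\geq M(R)K_n$ such that
$$\exists s,\qquad|s-t_n|\leq R^2L^{-2}\quad\text{and}\quad\omega(s,L)>\eta .$$
We set $L_n(R)=\infty$ if there is no such $L$. For fixed $R$, we have
$L_n(R)/K_n\to\infty$.

By a diagonal argument and \eqref{free}, we can let $R_n\to\infty$ so slowly that
$H_n=M(R_n)K_n$ and $L_n=L_n(R_n)$ satisfy
\begin{gather}
\label{slow1}
L_n\geq R_n^2H_n,\\
\label{slow2}
\bar\beta(t_n,MK_n)\leq\beta_M+R_n^{-1}\quad\text{for }1\leq M\leq R_nM(R_n),\\
\label{slow3}
\|P_Lv_-(s)\|_{2^*}\leq R_n^{-1}\quad\text{for }L\geq K_n,\ |s-t_n|\leq K_n^{-2}.
\end{gather}
By construction, $\omega\leq\eta$ on the set
$$\CCC_n=\big\{(s,L):\ H_n\leq L<L_n,\ |s-t_n|\leq R_n^2L^{-2}\big\}.$$
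On this set we also have $|s-t_n|\leq K_n^{-2}$. By \eqref{slow3}, Lemma
\ref{L:decay} applies, with $t_0=0$, to any $\NNN_R(t,K)\subset\CCC_n$ with
$R\leq R_n$.

If $R_nH_n\leq K\leq L_n/R_n$, then $\NNN_{\sqrt{R_n}}(t_n,K)\subset\CCC_n$, and
\eqref{beta_small} gives $\bar\beta(t_n,K)\leq CR_n^{-\kappa_1/2}$. We combine
this with \eqref{slow2}, \eqref{typical} and the bound
$\Gamma\leq C\bar\alpha\bar\beta$, and obtain
\begin{equation}
\label{gap1}
\lim_{M\to\infty}\limsup_{n\to\infty}
\sum_{MK_n\leq K\leq L_n/R_n}\Gamma(t_n,K)=0 .
\end{equation}
If $L_n=\infty$ along a subsequence, this is \eqref{last}. From now on we assume
that $L_n$ is finite. We choose $s_n$ such that $|s_n-t_n|\leq R_n^2L_n^{-2}$ and
$\omega(s_n,L_n)>\eta$.

\EMPH{Step 3: the intermediate scales} Let $t_n'$ be any times, defined along a
subsequence, such that
\begin{equation}
\label{window}
L_n^2|t_n'-s_n|=o(R_n^2).
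\end{equation}
Then $|t_n'-t_n|\leq2R_n^2L_n^{-2}=o(K_n^{-2})$ for large $n$. We check that (c)
holds for $k=m+1$, with the times $t_n'$ and $K_n^{m+1}=L_n$.

If $K\leq L_n/R_n$, then $\Gamma(t_n',K)\leq C\Gamma(t_n,K/2)$ by \eqref{shift},
and these terms are controlled by \eqref{gap1}. Let now $K=L_n/M$ with
$4\leq M\leq R_n$, and $(s,L)\in\NNN_{\sqrt M/2}(t_n',K)$. By \eqref{slow1},
$H_n\leq L\leq L_n/4$. Furthermore
$$|s-t_n|\leq2R_n^2L_n^{-2}+\frac M4K^{-2}
\leq\Big(\frac{R_n^2}8+\frac{M^2}{16}\Big)L^{-2}\leq R_n^2L^{-2}.$$
Thus $\NNN_{\sqrt M/2}(t_n',K)\subset\CCC_n$, and
$\Gamma(t_n',L_n/M)\leq CM^{-\kappa_1/2}$ by Lemma \ref{L:sum}. This is summable
in $M$, which proves (c).

For fixed $s\in\RR$ and $M\geq2$, the point $(t_n'+sL_n^{-2},L_n/M)$ belongs to
$\CCC_n$ for large $n$. Hence any limit of translates of $u^{t_n',L_n}$ satisfies
\eqref{no_large} with $K_0=1$. By \S\ref{SS:radiation}, it belongs to $\RRR$ if it
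is not zero.

\EMPH{Step 4: maximizing the number of profiles} Consider all subsequences, all
times $t_n'$ satisfying \eqref{window}, and all families of profiles of
$u^{t_n',L_n}$. By Step 3 these families have at most $B^2/c_0^2$ elements. One of
them is not empty: by interpolation, $\omega(s_n,L_n)>\eta$ implies that
$\|P_1u^{s_n,L_n}(0)\|_\infty$ is bounded from below. We choose $t_n'$ and a
family $(U^j,x_n^j)_{1\leq j\leq J}$ for which $J$ is maximal. This family is
complete and not empty. It remains to show that each $U^j$ is a bound state.

Let $\tau_k$ be a real sequence. By Lemma \ref{L:splitting}, after extraction in
$k$, each sequence $U^j(\tau_k+\cdot)$ has a complete family of profiles
$(U^{j,i},y_k^{j,i})_{1\leq i\leq J_j}$, with $J_j\geq1$. Write
$u_n=u^{t_n',L_n}$. Choose an increasing sequence $n_k$ such that
$|\tau_k|\leq R_{n_k}$,
$$j\neq j'\Longrightarrow|x_{n_k}^j-x_{n_k}^{j'}|\geq k+2\max_{l,i}|y_k^{l,i}|,$$
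and such that, for all $j,i$, the difference
$$u_{n_k}\big(\tau_k+\cdot,\ x_{n_k}^j+y_k^{j,i}+\cdot\big)
-U^j\big(\tau_k+\cdot,\ y_k^{j,i}+\cdot\big)$$
has norm at most $1/k$ in $C^0([-k,k],L^2(|x|\leq k))$. The times
$t'_{n_k}+\tau_kL_{n_k}^{-2}$ satisfy \eqref{window}, and all the $U^{j,i}$
together form a family of profiles for them. By maximality $\sum_jJ_j\leq J$, so
that $J_j=1$ for all $j$.

By Lemma \ref{L:splitting}, every sequence $U^j(\tau_k)$ therefore has a
subsequence which converges in $L^2$ after translation. The limit is not zero,
since the mass is conserved. Let $x(t)$ be the center of a unit ball carrying the
largest possible part of the mass of $U^j(t)$. The preceding translations differ
from $x(\tau_k)$ by a bounded sequence, and thus $\{U^j(t,\cdot+x(t))\}$ has
compact closure in $L^2$. By \eqref{holder} and Proposition \ref{P:mass},
$U^j\in C^0(\RR,L^2)\cap L^\infty(\RR,H^1)$. Hence $U^j$ is a bound state, and the
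times $t_n'$ with $K_n^{m+1}=L_n$ give a chain of length $m+1$.
\end{proof}

\subsection{End of the proof}
\EMPH{Step 1: the construction stops} Given a chain of length $m$, let
$U^1,\ldots,U^J$ be the list of all the profiles in (b), for $k=1,\ldots,m$. If
$(U^j,x_n^j)$ is a profile of $u^{t_n,K_n^k}$, we set $\lambda_{j,n}=1/K_n^k$ and
$x_{j,n}=x_n^j/K_n^k$. Then \eqref{param} holds. By \S\ref{SS:radiation},
\begin{equation}
\label{weak}
\lambda_{j,n}^{\frac N2-1}(u-v)\big(t_n,\lambda_{j,n}\cdot+x_{j,n}\big)
\rightharpoonup U^j(0)\quad\text{in }\hdot,
\end{equation}
and the same is true with $u$ in place of $u-v$. By orthogonality and Proposition
\ref{P:mass}, $m\leq J\leq B^2/c_0^2$. After finitely many applications of Lemma
\ref{L:step}, we thus reach a chain which satisfies \eqref{last}.

In view of \eqref{param} and \eqref{weak}, the strong convergence \eqref{decompo}
is equivalent to
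\begin{equation}
\label{goal}
\lim_{n\to\infty}\|\nabla(u-v)(t_n)\|_2^2=\sum_{j=1}^J\|\nabla U^j(0)\|_2^2 .
\end{equation}
We compute the left-hand side with Lemma \ref{L:energy}.

\EMPH{Step 2: the largest scales} We show that for all $M$,
\begin{equation}
\label{top}
\lim_{n\to\infty}\sum_{K\leq MK_n^0}|T(t_n,K)|=0 .
\end{equation}
Let $t^*=0$ if $T_+=+\infty$, and $t^*=T_+$ otherwise. Let $I_n$ be the interval
between $t_n$ and $t^*$. Its length is at most $C(K_n^0)^{-2}$. By
\eqref{one_side},
$$|T(t_n,K)|^2\leq C\big(K/K_n^0\big)^2\sup_{s\in I_n}\beta(s,K).$$
For fixed $L$ and $s\in I_n$, \eqref{b_mu} and Lemma \ref{L:growth} give
$b(s,LK_n^0)\leq C_L\,\mu(t^*,LK_n^0)$. This tends to $0$ by \eqref{mu}, since
$K_n^0$ tends to $0$ or to $\infty$. Dominated convergence gives \eqref{top}.

\EMPH{Step 3: the scales of the profiles} Let $U^j$ be a profile of
$u^{t_n,K_n^k}$. The norm of $Y$ is weakly lower semicontinuous, and thus
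$$\Gamma[U^j](0,L)\leq\liminf_{n\to\infty}\Gamma(t_n,LK_n^k).$$
By Fatou's lemma, (c) and \eqref{last}, $\sum_L\Gamma[U^j](0,L)<\infty$. Since
$|T^\Pi|\leq C\Gamma$, we can take $\Pi=P_{\leq H}$ in \eqref{double2} and let
$H\to\infty$. This gives
\begin{equation}
\label{profile_energy}
\|\nabla U^j(0)\|_2^2=\sum_LT[U^j](0,L).
\end{equation}
For fixed $M$, Lemma \ref{L:decoupling} yields
$$\lim_{n\to\infty}\sum_{k=1}^m\ \sum_{K_n^k/M<K<MK_n^k}T(t_n,K)
=\sum_{j=1}^J\ \sum_{1/M<L<M}T[U^j](0,L).$$
By \eqref{top}, (c) and \eqref{last}, the sum of $|T(t_n,K)|$ over all other
values of $K$ tends to $0$ when $n\to\infty$ and then $M\to\infty$. Lemma
\ref{L:energy} and \eqref{profile_energy} now give \eqref{goal}. This completes
the proof of Theorem \ref{T:general}.\qed

\section{Radial solutions}
\label{S:radial}

We turn to Theorem \ref{T:radial}. Let $A=-\frac i2(x\cdot\nabla+\nabla\cdot x)$
be the generator of dilations on $L^2$, and $\Pi_\pm$ its spectral projections on
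$\{\pm A>0\}$. They commute with dilations, and $\Pi_++\Pi_-=1$. We will use the
following propagation estimate \cite{Pe,Jen}. If $\chi\in C_c^\infty((0,\infty))$
and $0\leq\gamma'<\gamma$, then
\begin{equation}
\label{perry}
\big\|\Pi_\pm e^{-it\Delta}\chi(-\Delta)g\big\|_2
\leq C\langle t\rangle^{-\gamma'}\|\langle x\rangle^\gamma g\|_2,
\qquad\pm t\geq0 .
\end{equation}

\subsection{A superlinear inequality}
\begin{lemma}
\label{L:weighted}
There exists $\theta\in(0,\frac1{10}]$ such that any radial weak solution
satisfies
$$\big\|\langle x\rangle^{19/10}P_1f(u(t))\big\|_2
\leq C\mu(t,1)^{\frac12+\theta}.$$
\end{lemma}

\begin{proof}
Write $\mu=\mu(t,1)\leq C$, $c_L=c(t,L)$, $u_1=P_{\leq1}u$, $u_2=P_{>1}u$ and
$w=|u|+|u_1|$. By \eqref{mu}, $c_L\leq CL^{-\delta}\mu^{1/2}$ for $L\leq1$, and
$c_L\leq C\min(1,L\mu^{1/2})$ for $L\geq1$. In particular
\begin{equation}
\label{u1u2}
\|u_1\|_\infty+\big\||\nabla|^{1+\delta}u_1\big\|_2+\|u_2\|_2\leq C\mu^{1/2},
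\end{equation}
the last two bounds being immediate from the definition of $\mu$. By Bernstein's
inequality and the radial Sobolev inequality,
$$|x|^{\frac N2-1}|P_Lu(x)|\leq C\min\big(L|x|,(L|x|)^{-1/2}\big)c_L .$$
Summing in $L$, we get $w\leq C\mu^{1/4}|x|^{\delta+1-N/2}$ for $|x|\geq1$. On the
unit ball, $w$ is $O(\mu^{1/2})$ in $L^2$ and $O(1)$ in $L^{2^*}$, and
$2(p-1)<2^*$. Hence, for a small $\theta>0$,
$$\|w^{p-1}\|_{L^2(|x|\leq1)}\leq C\mu^\theta,\qquad
w^{p-1}\leq C\mu^\theta|x|^{2\delta-2}\ \text{ for }|x|\geq1 .$$
Since $|f(u)-f(u_1)|\leq Cw^{p-1}|u_2|$, this difference is
$O(\mu^{\frac12+\theta})$ in $L^1(|x|\leq1)+\langle x\rangle^{-19/10}L^2$.
Furthermore, by Hardy's inequality and \eqref{u1u2},
$$\big\|\langle x\rangle^{19/10}\nabla f(u_1)\big\|_2
\leq C\mu^\theta\big\||x|^{-\delta}\nabla u_1\big\|_2
\leq C\mu^{\frac12+\theta}.$$
The lemma follows, since $P_1$ and $P_1\Delta^{-1}\operatorname{div}$ are
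convolutions with Schwartz functions.
\end{proof}

If $u$ is a radial weak solution on $I$ and $t\in I$, we define
\begin{multline*}
Z_K[u](t)=-i\int_{I\cap(t,+\infty)}\Pi_+e^{i(t-s)\Delta}P_Kf(u(s))\,ds\\
+i\int_{I\cap(-\infty,t)}\Pi_-e^{i(t-s)\Delta}P_Kf(u(s))\,ds .
\end{multline*}

\begin{lemma}
\label{L:Z}
These integrals converge absolutely in $L^2$, and
\begin{equation}
\label{superlinear}
K\|Z_K[u](t)\|_2\leq C\mu(t,K)^{\frac12+\theta}.
\end{equation}
If the $u_n$ are radial and $u_n\to U$, then $Z_K[u_n](t)\to Z_K[U](t)$ in $L^2$
for all $t$ and $K$.
\end{lemma}

\begin{proof}
We may assume $K=1$. By \eqref{perry} and Lemmas \ref{L:weighted} and
\ref{L:growth}, the $L^2$ norm of the integrand is at most
$$C\langle t-s\rangle^{-\frac95+(1+\delta)(\frac12+\theta)}
\mu(t,1)^{\frac12+\theta}
\leq C\langle t-s\rangle^{-\frac{11}{10}}\mu(t,1)^{\frac12+\theta}.$$
This proves \eqref{superlinear}. If $u_n\to U$, then for each $s$ the functions
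$P_1f(u_n(s))$ are uniformly bounded and converge pointwise to $P_1f(U(s))$. By
Lemma \ref{L:weighted} they converge in $L^2$. Dominated convergence in $s$ gives
the last statement.
\end{proof}

\subsection{Proof of Theorem \ref{T:radial}}
Let $t_n\to T_+$ and $w_n=(u-v)(t_n)$. We write
$w_n^K(x)=K^{1-N/2}w_n(x/K)$. We apply $\Pi_+$ to the Duhamel formula for $u-v$
from $T_+$, and $\Pi_-$ to the Duhamel formula for $u-v_-$ from $0$. This gives
\begin{equation}
\label{inout}
P_K(u-v)(t)=Z_K[u](t)+\Pi_-P_K(v_--v)(t).
\end{equation}
Let $d_K=K\|P_K(u_0-v_0)\|_2$, which is a fixed square-summable sequence. By
\eqref{superlinear},
\begin{equation}
\label{envelope}
K\|P_Kw_n\|_2\leq C\mu(t_n,K)^{\frac12+\theta}+d_K .
\end{equation}

\EMPH{Step 1: compactness at one frequency} Let $K_n$ be any dyadic sequence.
After extraction we are in one of two cases.

Assume first that $K_n^2\ell(t_n)$ is bounded. We claim that
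$P_Kw_n^{K_n}\to0$ in $L^2$ for all $K$. If $T_+<\infty$ and $K_n$ is bounded,
this follows from \eqref{L2limit}. Otherwise we may assume that $K_n$ tends to $0$
or to $\infty$, so that $d_{KK_n}\to0$. With $t^*$ as in the proof of \eqref{top},
Lemma \ref{L:growth} gives $\mu(t_n,KK_n)=O(\mu(t^*,KK_n))$, which tends to $0$.
The claim then follows from \eqref{envelope}.

Assume next that $(t_n,K_n)$ is admissible, and that $u^{t_n,K_n}\to U$. Fix $s$
and $K$. Then
$$K_n\big\|\Pi_-P_{KK_n}(v_--v)(t_n+sK_n^{-2})\big\|_2\longrightarrow0 .$$
Indeed, this is clear if $K_n$ tends to $0$ or to $\infty$. If $K_n$ is constant,
then $T_+=+\infty$, and it follows from \eqref{perry} and a density argument. By
\eqref{inout} and Lemma \ref{L:Z}, $P_K(u-v)^{t_n,K_n}(s)$ converges strongly to
$Z_K[U](s)$. Its weak limit is $P_KU(s)$, by \S\ref{SS:radiation}. Therefore
\begin{equation}
\label{UZ}
P_KU(s)=Z_K[U](s)\quad\text{and}\quad P_Kw_n^{K_n}\to P_KU(0)\text{ in }L^2 .
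\end{equation}

\EMPH{Step 2: the limits are bound states} Let $U$ be as in \eqref{UZ}, with
$U(0)\neq0$. In this step $c$ and $\mu$ refer to $U$. By \eqref{superlinear},
\begin{equation}
\label{closed}
c(s,K)\leq C\mu(s,K)^{\frac12+\theta}.
\end{equation}
Summing the squares and using \eqref{mu}, we get
$\|\nabla U(0)\|_2^2\leq C\|\nabla U(0)\|_2^{2+4\theta}$. Thus
$\|\nabla U(0)\|_2\geq c_2$, for some $c_2=c_2(N,B)>0$.

Let $\mu_K=\mu(0,K)$, and let $k(K,L)=\min((L/K)^{2\delta},(K/L)^2)$ be the kernel
in \eqref{mu}. Since $\mu_K\to0$ as $K\to0$, \eqref{mu} and \eqref{closed} show
that for any $\eps>0$ there is $K_0$ such that
$$\forall K\leq K_0,\qquad
\mu_K\leq\eps\sum_{L\leq K_0}k(K,L)\mu_L+C(K/K_0)^2 .$$
Fix $\gamma\in(0,2)$ with $\gamma(1+2\theta)>2$. We have $\sum_Lk(K,L)\leq C$ and
$\sum_Lk(K,L)L^\gamma\leq CK^\gamma$. Choosing $\eps$ small and iterating the
inequality, we obtain $\mu_K\leq C_UK^\gamma$. By \eqref{closed},
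$c(0,K)^2\leq C_UK^{\gamma(1+2\theta)}$, and hence $U(0)\in L^2$.

By conservation of mass, $U\in L^\infty(\RR,H^1)$ and
$\mu(s,K)\leq K^2\|U(0)\|_2^2$. Using \eqref{closed} once more, we find
$$\forall s,K,\qquad\|P_KU(s)\|_2\leq C_U\min(K^{2\theta},K^{-1}).$$
For any real sequence $s_k$, a subsequence of $U(s_k+\cdot)$ converges in the
sense of Section \ref{S:weak}. By \eqref{UZ} and Lemma \ref{L:Z}, $P_KU(s_k)$ then
converges in $L^2$ for each $K$. Summing in $K$, we see that $U(s_k)$ converges in
$L^2$. Hence $U$ is a radial bound state.

\EMPH{Step 3: the remainder} Consider, along subsequences, families of dyadic
sequences $K_n^1,\ldots,K_n^J$ such that $|\log(K_n^j/K_n^k)|\to\infty$ for
$j\neq k$, and such that each $w_n^{K_n^j}$ has a nonzero weak limit. By Steps 1
and 2, after extraction, each $(t_n,K_n^j)$ is admissible and the weak limit is
$U^j(0)$, where $U^j$ is a radial bound state. By orthogonality,
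$J\leq B^2/c_2^2$. We choose a family for which $J$ is maximal, and we let
$\lambda_{j,n}=1/K_n^j$, $x_{j,n}=0$. Let $\rho_n$ be the function whose norm
appears in \eqref{decompo}.

Let $K_n$ be any dyadic sequence. By the maximality of $J$,
$\rho_n^{K_n}\rightharpoonup0$. By Step 1, $P_1\rho_n^{K_n}$ is relatively compact
in $L^2$, and so it tends to $0$. Since $K_n$ is arbitrary,
$$\eps_n:=\sup_KK\|P_K\rho_n\|_2\longrightarrow0 .$$
Let $e_L^j=L\|P_LU^j(0)\|_2$. By \eqref{envelope},
\begin{multline*}
\|\nabla\rho_n\|_2^2\leq
C\sum_K\min\big(\eps_n^2,\mu(t_n,K)^{1+2\theta}\big)\\
+C\sum_K\min\big(\eps_n^2,d_K^2\big)
+C\sum_{j=1}^J\sum_L\min\big(\eps_n^2,(e_L^j)^2\big).
\end{multline*}
The last two terms tend to $0$ by dominated convergence. By \eqref{mu}, the first
one is at most
$$C\eps_n^{\frac{4\theta}{1+2\theta}}\sum_K\mu(t_n,K)
\leq C\eps_n^{\frac{4\theta}{1+2\theta}} .$$
Hence $\rho_n\to0$ in $\hdot$, which proves Theorem \ref{T:radial}.\qed

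\end{document}
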